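# A Forecasting Approach to Distributed Incremental Cycle Detection

Claude

*Autonomous unpublished manuscript*

**Abstract.** In *distributed incremental cycle detection* the vertices of a directed graph are processors, arcs arrive one at a time, and the processors must notice when a cycle forms while exchanging few short messages. Cohen, Fiat, Kaplan and Roditty gave algorithms that send $O(m^{3/2}\sqrt{\log n})$ and $O(n^2\log n)$ messages.

We give a deterministic algorithm that sends $O(m\log^5 n)$ messages when the arcs arrive on the links of a fixed network, and a randomized algorithm that sends $m\cdot n^{o(1)}$ messages when each arc brings its own link. Both maintain the strong components. The same method computes an exact maximum flow, and hence a maximum bipartite matching, with $\tilde O(m)$ messages.

## 1 Introduction

Consider a directed graph on $n$ processors that grows by arc insertions. The processors communicate over bidirectional links, in messages of $O(\log n)$ bits. After each insertion they must know whether the new arc closed a cycle. Reporting every arc to a coordinator can cost a diameter's worth of messages per arc. Cohen, Fiat, Kaplan and Roditty [15] designed random labels that do better, and bounded the expected number of messages by $O(m^{3/2}\sqrt{\log n})$ and by $O(n^2\log n)$.

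We show that an almost linear number of messages is enough, in two settings. In a *fixed network* the $m$ links are present from the start and arcs are inserted along them. In a *growing network*, which is the setting of [15], a link appears only together with an arc. Our algorithms continue past the first cycle and *maintain the strong components*: each node knows a name for its component, and the tail of each arc knows whether the arc lies on a cycle.

**Theorem 1.1.** *In a connected fixed network with $m$ links, the strong components can be maintained deterministically, under any sequence of insertions, with $O(m\log^5 n)$ messages in total, preprocessing included.*

**Theorem 1.2.** *In a growing network there is a randomized algorithm that processes any sequence of $m$ insertions, fixed in advance, with $m\cdot 2^{O(\sqrt{\log n\log\log n})}$ expected messages. It never reports a false cycle. With probability at least $1-1/n$ it maintains the strong components correctly throughout.*

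The method applies beyond cycle detection.

**Theorem 1.3.** *In a connected network with $m$ links and directed integer capacities of size $n^{O(1)}$, an exact integral maximum $s$–$t$ flow can be computed deterministically with $O(m\log^9 n)$ messages. The same holds for maximum bipartite matching.*

In each case the number of rounds obeys the same bound as the number of messages.

Here is the idea. We use a hierarchy of clusters in which the clusters of radius about $\ell$ together keep track of about $m/\ell$ vertices. Each cluster can then afford a polylogarithmic number of exchanges per tracked vertex. This is far too little to transmit the reachability relation among these vertices. Instead, each cluster keeps a *forecast*. It consists of a guessed position $x_v$ of each tracked vertex in the topological order, and a metric $\rho(u,v)$ that measures the uncertainty in $x_v-x_u$. Forecasts have two useful properties:

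1. The statement "$v$ follows $u$ by a margin proportional to $\rho(u,v)$" is preserved under concatenation of paths. Approximate agreement between neighboring clusters therefore gives exact answers, even for very long cycles.
2. There is a concave function of forecasts whose relevant range is $O(\log n)$ per vertex, and which is strongly concave in every pair $u,v$ at the scale $\rho(u,v)$. Every disagreement can therefore be turned into one short message that lowers a global potential.

As is customary for message complexity, we do not charge for local computation, which here consists of solving convex programs. We claim no new sequential time bound, and we do not maintain a topological order. For growing networks we do not reach a polylogarithmic overhead.

**Related work:** Sequential incremental cycle detection takes total time $O(m^{3/2})$ by Haeupler et al. [20], and $O(m\min\{m^{1/2},n^{2/3}\})$ or $O(n^2\log n)$ by Bender et al. [7]. Bernstein and Chechik [8] obtained $\tilde O(m\sqrt n)$. Bhattacharya and Kulkarni [10] obtained $\tilde O(m^{4/3})$, and this was extended to strong components in [9]. Even an ideal distributed implementation of these search-based algorithms would inherit a polynomial overhead per arc. Chen et al. [12] reached $m^{1+o(1)}$ time with an interior point method. It relies on global data structures, and we know of no way to run it with few messages.

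Changing inputs on a fixed network were studied, for round complexity, by Foerster et al. [17]. Dufoulon et al. [16] compute a maximum bipartite matching with $\tilde O(n^2)$ messages. In the two-party model, static strong components need only $O(n\log n)$ bits [13]. Blikstad et al. [11] used cutting planes to find a maximum bipartite matching with $\tilde O(n)$ bits, and asked about maximum flow (see Corollary 6.2).

Several ingredients are borrowed. Our trades are steps of Lagrangian dual decomposition, in the spirit of agreement protocols [1] and cost-function markets [2]. Our metrics are the $\ell_2^2$ metrics of [4], and combining them with vertex potentials resembles [3]. Lemma 3.2 uses John's optimality conditions [21] and a determinant inequality due to Ball [6]. The clusters come from ball growing [5], random shifts [22] and sampling along paths [23]. Section 6 uses an exponential congestion penalty as in [19], and flow rounding as in [14].

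**Organization of this paper:** Section 2 defines the model and the hierarchy. Section 3 introduces forecasts. Section 4 presents the dynamic algorithm and counts its messages. Section 5 builds the hierarchy and proves Theorems 1.1 and 1.2. Section 6 proves Theorem 1.3.

## 2 Preliminaries

Nodes have distinct $O(\log n)$-bit names and know $n$. An insertion is announced to both endpoints and is processed completely before the next one. There are no loops or repeated arcs. An arc is *cyclic* if it lies on a directed cycle.

The preprocessing of Section 5.1 uses synchronous rounds. Everywhere else only one message is in transit at a time: a node that invokes a procedure at another node waits for it to return. No synchrony is needed there.

A *route* is a walk that is recorded, by name and position, at the nodes it visits. Recording it, or sending a message along it in either direction, costs a number of messages proportional to its length.

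We first reduce the degrees. Each node simulates one copy of itself for each incident link, and consecutive copies are joined by a link carrying two opposite arcs. An inserted arc joins the two copies that belong to its link. An arc is cyclic exactly when its image is. Let $V$ be the set of copies, which we call *vertices*. Then $|V|\le 2m$, and each vertex has at most three links and six arcs.

A *relay system* of depth $h$ consists of sets $V=B_0\supseteq B_1\supseteq\dots\supseteq B_h=\emptyset$ and of vertex sets called *bags*, with the following properties.

- Each arc $(u,v)$ has a bag $\{u,v\}$ of level $0$, whose *leader* is $u$.
- A bag of level $j$, for $1\le j\le h$, is a subset of $B_{j-1}$ and also has a leader.
- Each member of a level-$j$ bag has a route of length at most $\ell_j$ to the leader, where $1=\ell_0\le\dots\le\ell_h$.
- Each vertex belongs to at most $\Delta$ bags of each level.

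Vertices and bags may be created over time, and bags may gain members. Nothing is ever removed. With $B_{-1}=V$ and $\ell_{h+1}=\ell_h$, the *size* of the system is
$$S=\Delta^2\sum_{j=0}^{h}\ell_{j+1}|B_{j-1}|.$$

Cutting a simple directed cycle $Z$ at its vertices in $B_j$ splits it into *$j$-segments*. If $Z$ has at most one such vertex, its only $j$-segment is $Z$ itself. We call $Z$ *covered* if, for every $j\ge1$ and every $j$-segment, the vertices of the segment that lie in $B_{j-1}$ (if any) belong to a single level-$j$ bag.

We always have $h=O(\log n)$. The nodes know a number $N=n^{O(1)}$ such that $S\le N$ at all times, and we take $N$ larger than $n$ and than a suitable constant. Put
$$\eta=N^{-6},\qquad \epsilon=\frac1{16h},\qquad \Gamma=6S\ln(1/\eta).$$

## 3 Properties of forecasts

For $U\subseteq V$ let $\bar U=U\cup\{0\}$, where $0$ is an extra *ground* vertex. For $u,v\in\bar U$ let $\chi_{uv}=\mathbf 1_v-\mathbf 1_u\in\mathbb R^U$, where $\mathbf 1_0=0$. Given $z=(x,X)$, with $x\in\mathbb R^U$ and $X$ a positive definite matrix indexed by $U$, put
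$$\delta_z(u,v)=\chi_{uv}^{T}x=x_v-x_u,\qquad \rho_z(u,v)=\chi_{uv}^{T}X\chi_{uv}.$$
Both are linear in $z$. We call $z$ a *forecast* on $U$ if

- $\rho_z$ satisfies the triangle inequality on $\bar U$,
- $|\delta_z(u,v)|\le\rho_z(u,v)$ for all $u,v\in \bar U$, and
- $X_{vv}=\rho_z(0,v)\le 1/2$ for all $v\in U$.

The forecasts on $U$ form a bounded convex set, and $0<\rho_z(u,v)\le1$ for $u\neq v$. Below, $e$ ranges over pairs of distinct elements of $\bar U$. Define
$$\psi_z(e)=4\rho_z(e)^2-\delta_z(e)^2,$$
$$J(z)=\max\{\ln\det Y:\ Y\succ0,\ \chi_e^TY\chi_e\le\psi_z(e)\text{ for all }e\},$$
$$R(z)=\ln\det X+J(z).$$
The first term of $R$ will control $\rho$, and the second will control $\delta$.

For $\tau:V\to[-\frac14,\frac14]$ we define a *reference forecast* $z^\tau$ on any $U$. Take $x=\tau$. Take $X$ to be $\eta I$ plus the Gram matrix, in $L^2(\mathbb R)$, of the indicators of the intervals between $0$ and $\tau_v$. With $\tau_0=0$, for $u\ne v$ we get
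$$\rho_{z^\tau}(u,v)=|\tau_u-\tau_v|+\begin{cases}\eta&\text{if }0\in\{u,v\},\\2\eta&\text{otherwise,}\end{cases}$$
so $z^\tau$ is indeed a forecast.

**Property 3.1.**

(a) *$R\le0$, and $R(z)\le R(z|_{U'})$ for $U'\subseteq U$.*

(b) *$R$ is continuous, and each set $\{z:R(z)\ge c\}$ is compact.*

(c) *$R(z^\tau)\ge-3|U|\ln(1/\eta)$.*

*Proof.* (a) We have $X_{vv}\le1$, and every feasible $Y$ has $Y_{vv}\le\psi_z(0,v)\le1$. Restrictions of forecasts and of feasible matrices remain feasible. Deleting row and column $v$ from a positive definite $M$ with $M_{vv}\le1$ does not decrease the determinant.

(b) Changing every $\psi_z(e)$ by a factor in $[1/t,t]$ changes $J$ by at most $|U|\ln t$. Also $R\le\ln\det X$, so these sets stay away from singular $X$.

(c) Here $X\succeq\eta I$. The matrix $Y=\eta^2I$ is feasible because $\psi\ge3\rho^2\ge3\eta^2$. ∎

The next lemma is the heart of the paper.

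**Lemma 3.2.** *Let $\bar z$ be a forecast such that $z^{\pm}=\bar z\pm(y,E)$ are forecasts. Write $y_e=\chi_e^Ty$ and $E_e=\chi_e^TE\chi_e$. Then for every pair $e$,*
$$R(\bar z)-\frac{R(z^+)+R(z^-)}2\ \ge\ \frac{\max\{y_e^2,E_e^2\}}{8\rho_{\bar z}(e)^2}.$$
*In particular, $R$ is concave.*

*Proof.* Write $\bar z=(\bar x,\bar X)$, and let $\rho_e,\delta_e,\psi_e$ denote values at $\bar z$. We treat the two terms of $R$ separately.

Let $\mu_i\in(-1,1)$ be the eigenvalues of $\bar X^{-1/2}E\bar X^{-1/2}$. The term $\ln\det X$ contributes
$$-\tfrac12\sum_i\ln(1-\mu_i^2)\ \ge\ \tfrac12\max_i\mu_i^2\ \ge\ \frac{E_e^2}{2\rho_e^2}.$$

Now let $Y$ attain $J(\bar z)$. The Karush–Kuhn–Tucker conditions give weights $w_e\ge0$, positive only on tight constraints, with
$$Y^{-1}=\sum_e w_e\,\chi_e\chi_e^T/\psi_e .$$
The vectors $c_e=Y^{1/2}\chi_e/\sqrt{\psi_e}$ have unit length when $w_e>0$, and $\sum_e w_ec_ec_e^T=I$. For any $M\succ0$, Jensen's inequality then gives
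$$\ln\det M=\operatorname{tr}\ln M=\sum_e w_e\,c_e^T(\ln M)c_e\le\sum_e w_e\ln(c_e^TMc_e).$$
Apply this to $M=Y^{-1/2}Y^{\pm}Y^{-1/2}$, where $Y^\pm$ attains $J(z^\pm)$. We obtain
$$J(z^\pm)-J(\bar z)\le\sum_e w_e\ln\frac{\psi_{z^\pm}(e)}{\psi_e}.$$

Since $\psi=(2\rho+\delta)(2\rho-\delta)$, the last ratio equals $(1\pm\alpha_e)(1\pm\beta_e)$, where
$$\alpha_e=\frac{2E_e+y_e}{2\rho_e+\delta_e},\qquad\beta_e=\frac{2E_e-y_e}{2\rho_e-\delta_e},$$
and all four factors are positive. So $J$ contributes at least $\frac12\sum_e w_e(\alpha_e^2+\beta_e^2)$.

We have $2y_e=\alpha_e(2\rho_e+\delta_e)-\beta_e(2\rho_e-\delta_e)$. By Cauchy–Schwarz, $4y_e^2\le10\rho_e^2(\alpha_e^2+\beta_e^2)$. As $\psi_e\ge3\rho_e^2$, this gives $\alpha_e^2+\beta_e^2\ge y_e^2/\psi_e$. Therefore $J$ contributes at least
$$\tfrac12\sum_{e'}w_{e'}\frac{y_{e'}^2}{\psi_{e'}}=\tfrac12\,y^TY^{-1}y\ \ge\ \frac{y_e^2}{2\chi_e^TY\chi_e}\ \ge\ \frac{y_e^2}{8\rho_e^2}$$
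for every pair $e$. Concavity follows from midpoint concavity and continuity. ∎

An *objective of weight* $\omega>0$ is a function $f=\omega R+q$ on forecasts, where $q$ is concave, upper semicontinuous and bounded above. We allow $q$ to take the value $-\infty$, though not everywhere. By Property 3.1(b), $f$ has a maximizer.

**Lemma 3.3.** *Let $z$ maximize an objective $f$ of weight $\omega$. Fix a pair $e$ and let $\rho=\rho_z(e)$.*

(a) *For a forecast $z'$, let $s=\max\{|\rho_{z'}(e)-\rho|,\ |\delta_{z'}(e)-\delta_z(e)|\}/\rho$. Then*
$$f(z)-f(z')\ge\tfrac{\omega}{36}\min\{s,s^2\}.$$
*In particular, the maximizer is unique.*

(b) *Let $g(z')=\gamma\rho_{z'}(e)-\delta_{z'}(e)$ with $0\le\gamma\le1$. If $|\theta|\rho\le\omega/72$, then*
$$\max(f+\theta g)\le f(z)+\theta g(z)+36\,\theta^2\rho^2/\omega .$$

*Proof.* (a) Suppose $s\le1$, and let $\bar z$ be the midpoint of $z$ and $z'$. Then $\rho_{\bar z}(e)\le3\rho/2$, so Lemma 3.2 gives
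$$f(z)\ge f(\bar z)\ge\tfrac12(f(z)+f(z'))+\omega s^2/72.$$
If $s>1$, apply this to $z+(z'-z)/s$ and use the concavity of $f$. Uniqueness holds because the values of $\rho$ and $\delta$ on all pairs determine the forecast.

(b) We have $|g(z')-g(z)|\le2s\rho$. By (a), the value of $f+\theta g$ at $z'$ exceeds its value at $z$ by at most $2|\theta|\rho s-\frac\omega{36}\min\{s,s^2\}$. This is nonpositive for $s\ge1$, and at most $36\theta^2\rho^2/\omega$ for $s\le1$. ∎

## 4 Preserving forecasts dynamically

Assume for now that a relay system is provided. Each bag has an *agent*, located at its leader. Any two bags of levels $j$ and $j+1$ with a common member have a *broker*, which is *adjacent* to their two agents. Both leaders keep a copy of the broker's record. They communicate over the routes through their first common member.

Agents and brokers are called *parties*. The vertex set $U_a$ of a party $a$ is its bag if $a$ is an agent, and the intersection of the two bags if $a$ is a broker. An agent of level $j$ has *tier* $2j$, and a broker between levels $j$ and $j+1$ has tier $2j+1$. Both have weight $\omega_a=\ell_{j+1}$. Thus a broker weighs no more than either of its agents, and its route has length at most twice its weight. By the definition of $S$,
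$$\sum_a\omega_a|U_a|\le2S.\tag{4.1}$$

Party $a$ has the objective $\omega_aR+p_a+\pi_a$ on the forecasts on $U_a$. The linear function $\pi_a$ records its past trades and is initially zero. The *base payoff* $p_a\le0$ is concave, and is zero except at agents of level $0$. For cycle detection, the agent of an arc $(u,v)$ has
$$p_a(z)=\begin{cases}0&\text{if }\delta_z(u,v)\ge\rho_z(u,v)-2\eta,\\-\infty&\text{otherwise.}\end{cases}\tag{4.2}$$

Let $z_a$ be the maximizer of the objective and $F_a$ the maximum. A party of tier $t$ has the *margin* $\gamma_a=\frac14-2t\epsilon\ge0$. Put
$$d_a(u,v)=\gamma_a\rho_{z_a}(u,v)-\delta_{z_a}(u,v).$$
Then $d_a(u,u)=0$ and $d_a(u,w)\le d_a(u,v)+d_a(v,w)$.

Let $a,a'$ be adjacent, with $a$ in the lower tier. They are *stable* if $d_{a'}(u,v)\le d_a(u,v)$ for all $u,v\in\bar U_a\cap\bar U_{a'}$. The leader that holds the agent among the two can test this without communication.

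*Trade$(a,a',u,v)$*, used when $d_{a'}(u,v)>d_a(u,v)$:

- Let $\omega$ be the broker's weight and $\sigma=\rho_{z_a}(u,v)+\rho_{z_{a'}}(u,v)$.
- Let $\theta$ be the power of two with $\epsilon\omega/144<\theta\sigma\le\epsilon\omega/72$.
- Let $g(z)=(\gamma_a-\epsilon)\rho_z(u,v)-\delta_z(u,v)$. Add $\theta g$ to $\pi_a$ and subtract it from $\pi_{a'}$.

*Settle$(a)$*, for an agent $a$. While $a$ is not stable with one of its brokers:

- Perform a trade with that broker.
- Send $u$, $v$ and $\log_2\theta$ to the broker's other agent $b$, whose leader updates its copy of the broker.
- Run Settle$(b)$ and wait for it to return.

*Join$(v,a)$*, used when a vertex $v$ enters a bag $a$:

- Inform the leader of $a$.
- For every bag $b$ of an adjacent level that $v$ has joined, tell both leaders to add $v$ to their broker, creating it if necessary.
- Run Settle$(a)$, and Settle$(b)$ for each such $b$.

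When an arc $(u,v)$ is inserted, we create its agent, run Join for $u$ and for $v$, and update the higher levels of the relay system. The agent $a$ of the arc *marks* it as soon as $\rho_{z_a}(u,v)<N^{-4}$.

Termination is proved in Section 4.1. Assuming it, all adjacent parties are stable when Join returns. Indeed, every change to an agent or to one of its brokers is followed by a test at that agent, and Settle returns only when the test succeeds.

**Lemma 4.1.** *Suppose that all adjacent parties are stable. For an arc $e=(u,v)$ with agent $a$, write $d_e=d_a(u,v)$. Then $\sum_{e\in Z}d_e\ge0$ for every covered cycle $Z$.*

*Proof.* Let $i<h$ be the largest index for which $Z$ meets $B_i$. Read the unique $(i+1)$-segment as starting and ending at a vertex of $B_i$. We prove the following by induction on $j\le i+1$: for every $j$-segment $Q$, from $u$ to $v$, some level-$j$ agent $b$ has $u,v\in U_b$ and
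$$d_b(u,v)\le\sum_{e\in Q}d_e.$$
The case $j=i+1$, where $u=v$, is the lemma.

For $j=0$ the segment is a single arc. For $j\ge1$, split $Q$ into $(j-1)$-segments with endpoints $u=u_0,u_1,\dots,u_s=v$. These endpoints lie in one level-$j$ bag $b$, because $Z$ is covered. Let $a_l$ be the agent that induction provides for the $l$-th piece. Both $u_{l-1}$ and $u_l$ belong to the broker between $a_l$ and $b$. Using stability twice gives $d_b(u_{l-1},u_l)\le d_{a_l}(u_{l-1},u_l)$. Sum over $l$ and apply the triangle inequality for $d_b$. ∎

### 4.1 Analysis of the number of messages

Our potential is $\Phi=\sum_aF_a$, which is initially zero. By Property 3.1(a), creating a party or adding a vertex to a party does not increase it.

**Lemma 4.2.** *A trade with a broker of weight $\omega$ decreases $\Phi$ by at least $\epsilon^2\omega/288$.*

*Proof.* The two margins are $\gamma_a$ and $\gamma_a-2\epsilon$. So the inequality $d_{a'}(u,v)>d_a(u,v)$ says that $g(z_{a'})-g(z_a)>\epsilon\sigma$. Lemma 3.3(b) applies to both parties. It shows that $F_a+F_{a'}$ changes by at most
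$$-\theta\epsilon\sigma+36\theta^2\sigma^2/\omega\ \le\ -\theta\epsilon\sigma/2\ \le\ -\epsilon^2\omega/288.\qquad∎$$

**Lemma 4.3.** *Consider any moment, and any $\tau:V\to[-\frac14,\frac14]$ for which $P=-\sum_ap_a(z^\tau)$ is at most $N^{3/2}$.*

(a) *The procedures above have sent $O(h^2(\Gamma+P))$ messages so far.*

(b) *Every party $a$ satisfies $\rho_{z_a}(e)\ge\rho_{z^\tau}(e)/N^2$ for all of its pairs $e$.*

*Proof.* The two terms added by a trade cancel at $z^\tau$, so $\sum_a\pi_a(z^\tau)=0$. By (4.1) and Property 3.1(c), the values of all the objectives at $z^\tau$ sum to at least $-\Gamma-P$. Hence
$$-\Gamma-P\le\Phi\le0.$$

By Lemma 4.2, the brokers' weights, summed over all trades, total at most $288(\Gamma+P)/\epsilon^2$. A trade and its return message cost $O(\omega)$ messages. The remaining cost of Join is $O(\omega_a)$ for each vertex added to a party $a$, which is $O(S)$ in total. This proves (a).

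Each $F_a$ is at least the value of $a$'s objective at $z^\tau$, and these excesses sum to at most $\Gamma+P$. By Lemma 3.3(a),
$$\rho_{z^\tau}(e)\le(1+36(\Gamma+P))\,\rho_{z_a}(e)\le N^2\rho_{z_a}(e),$$
which proves (b). ∎

In both of our applications a suitable $\tau$ exists at every moment. So Settle terminates, and all values $\rho_{z_a}(e)$ stay at least $N^{-8}$. Hence $\epsilon/288\le\theta\le N^9$, and a trade is described by $O(\log n)$ bits.

**Theorem 4.4.** *Given a relay system, the algorithm with base payoffs (4.2) sends $O(h^2S\log n)$ messages. It marks only cyclic arcs. At the end of each insertion, every arc of every covered cycle is marked.*

*Proof.* At any moment, number the current strong components $1,2,\dots$ in topological order, and give the vertices of component $i$ the value $\tau_v=i/(4N)$. Then $z^\tau$ satisfies every constraint in (4.2), so $P=0$. Lemma 4.3(a) gives the message bound.

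If $e$ is not cyclic, then $\rho_{z^\tau}(e)\ge1/(4N)$. By Lemma 4.3(b), its agent has $\rho(e)\ge1/(4N^3)>N^{-4}$. So $e$ is not marked.

Let $Z$ be a covered cycle, and for each arc $e$ of $Z$ let $\rho_e$ be the value of $\rho$ on $e$ at its own agent. By (4.2), $d_e\le2\eta-\frac34\rho_e$. Lemma 4.1 gives $\sum_{e\in Z}\rho_e\le\frac83N\eta<N^{-4}$. So all arcs of $Z$ are marked. ∎

The strong components are the connected components formed by the cyclic arcs. To name them, keep a spanning tree of marked arcs in each. When a newly marked arc joins two trees, traverse them alternately, with doubling budgets, until one is exhausted. Then rename that one. It is at most a constant factor larger than the other, so this costs $O(m\log n)$ messages overall.

## 5 Building the relay system

### 5.1 Fixed networks

**Lemma 5.1.** *In a connected fixed network, $O(m\log^2n)$ messages and rounds suffice to construct deterministically a relay system with $\Delta=O(1)$ and $S=O(m\log^2n)$. For every $j\ge1$ and every walk whose internal vertices avoid $B_j$, the vertices of the walk that lie in $B_{j-1}$ belong to one level-$j$ bag. In particular, every cycle is covered.*

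*Proof.* Compute a spanning tree, using $O(m+n\log n)$ messages [18], and count $|V|$. Let $h$ be the least integer with $2^h>|V|$. For each $j=1,\dots,h$, put $D=2^j$ and partition the links into clusters as follows.

Tour the spanning tree. On reaching a vertex $c$ that has an unassigned link, let $\nu(r)$ be the number of vertices within distance $r$ of $c$ along unassigned links. Find the least $i\ge0$ with
$$\nu((i+1)D)\le2\nu(iD).$$
Clearly $i\le\log_2|V|$. The $D$ layers at distances $iD+1,\dots,(i+1)D$ hold at most $\nu(iD)$ vertices. Repeatedly keep the half of these layers with fewer vertices. This finds a layer $r$ with at most $\nu(iD)/D$ vertices, which we call *$j$-separators*. The new cluster has leader $c$. It takes all unassigned links with an endpoint at distance less than $r$, and its vertices are the endpoints of these links.

The step uses $O(\log n)$ breadth-first searches and counts, each with $O(\nu(iD))$ messages and rounds. At least $\nu(iD)$ vertices lose all their unassigned links and are never explored again. So the level costs $O(m\log n)$ messages and has at most $|V|/2^j$ separators. In particular, level $h$ has none.

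For $j\ge1$, let $B_j$ consist of the separators of levels $j$ and above, so that $|B_j|\le2|V|/2^j$. The level-$j$ bags are the intersections of the clusters with $B_{j-1}$. The search trees give routes with $\ell_j=O(2^j\log n)$. A vertex has at most three links, so it lies in at most three bags of each positive level. Thus $S=O(m\log^2n)$, which also bounds the cost of recording the routes.

Finally, if a vertex is not a $j$-separator, then the first cluster that takes one of its links takes all of them. So a walk whose internal vertices avoid $B_j$ stays in one cluster. ∎

Lemma 5.1 and Theorem 4.4 prove Theorem 1.1.

### 5.2 Growing networks

Let $C$ be a sufficiently large constant, and put
$$k=2^{\lceil\sqrt{\log n\log\log n}\,\rceil},\qquad h=\lceil\log_kn^2\rceil,\qquad r=4k.$$
A new vertex draws a uniform number in $[0,1]$. For $j<h$, it belongs to $B_j$ if this number is at most $C\ln n/k^j$.

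Let $H_j$ be the bipartite graph that joins each $v\in B_j$ to the level-$j$ bags containing it. Each edge of $H_j$ is a route, and $H_j$ only grows. We obtain the bags of level $j+1$ from $H_j$.

Each node $c$ of $H_j$ draws an independent integer $G_c\ge0$ with $\Pr[G_c\ge i]=2^{-i}$. Define
$$\mathrm{val}(c,w)=rG_c-\mathrm{dist}_{H_j}(c,w),\qquad M(w)=\max_c\mathrm{val}(c,w)\ge0.$$
Say that $c$ is *close* to $w$ if $\mathrm{val}(c,w)\ge M(w)-2r$.

Each node $w$ keeps $M(w)$ and stores some nodes $c$, each with a value. A new node is first added in isolation and stores itself with value $rG_w$. A new edge is processed in two passes.

1. Its endpoints exchange their values of $M$. Increases are propagated until $M$ is correct everywhere.
2. Each endpoint offers the other all its stored nodes, with their values reduced by one. A node $w$ accepts an offer $(c,\lambda)$ if $\lambda\ge M(w)-2r$ and $\lambda$ exceeds any value it has stored for $c$. It then records the sender and offers $(c,\lambda-1)$ to all its neighbors.

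When a vertex $v\in B_j$ first stores $c$, it joins the level-$(j+1)$ bag of $c$, which is led by the processor holding $c$. It records a route to $c$ by following senders, and runs Join. If $v\in B_{j+1}$, the resulting edge of $H_{j+1}$ is processed at once.

We impose two caps. Each $G_c$ is truncated at $\bar G=\lceil C\log n\rceil$, and no node stores more than $\Delta=\Theta(\log^2n)$ nodes. Stored values lie in $[-2r,r\bar G]$ and increase strictly along senders. So we may take $\ell_j=L^j$, where $L=r(\bar G+2)$. Thanks to the caps, we always have a relay system, and $S\le n^{O(1)}$.

**Lemma 5.2.** *With probability at least $1-1/(2n)$, neither cap ever takes effect. In that case, after each insertion, every node stores all the nodes that are close to it.*

*Proof.* Fix a level $j$, the sets $B_i$, and all random choices at lower levels. This fixes the evolution of $H_j$, which has $n^{O(1)}$ nodes and steps. Consider level $j$ without its caps. With high probability, all $G_c$ are at most $\bar G$.

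An offer never exceeds the true value, and $M$ is correct during the second pass. So a node is stored at $w$ only if it is close to $w$ at some time. We bound the number of such nodes.

Fix $w$ and an integer $i\in[-2,\bar G]$. Let $A_t(i)$ be the set of nodes $c$ with $\mathrm{val}(c,w)\ge ir$ at time $t$. It grows with $t$, different nodes belong to it independently, and
$$\Pr[c\in A_t(i+3)]\ge\tfrac18\Pr[c\in A_t(i)].$$
Let $t^*$ be the first time at which $\mathrm E|A_t(i)|\ge C\ln n$. With probability at least $1-n^{-C/8}$, the set $A_{t^*}(i+3)$ is nonempty. From then on, no node with value in $[ir,(i+1)r)$ is close to $w$. Any such node that was close earlier lies in $A_{t^*-1}(i)$, which has $O(\log n)$ elements with high probability by Chernoff's bound. If $t^*$ does not exist, apply Chernoff's bound at the final time. Summing over $i$ gives $O(\log^2n)$ nodes, and a union bound over $w$ and $j$ proves the first claim.

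For the second claim, we show by induction on the distance that a close node $c$ is stored at $w$ with its exact value. This is clear if $c=w$. Otherwise let $w'$ follow $w$ on a shortest path to $c$. Since $M(w')\le M(w)+1$, the node $c$ is close to $w'$, which therefore stores its exact value. The corresponding offer was made to $w$ when that value was stored or when the edge appeared. At that time $M(w)$ was no larger than it is now. So $w$ accepted the offer or already had that value. ∎

*Proof of Theorem 1.2.* A node of $H_j$ raises $M$ at most $L$ times and accepts at most $\Delta(L+1)$ offers. The graph $H_j$ has at most $\Delta|B_j|$ edges, each of length at most $\ell_j$. So maintaining all the levels costs $O(S)$ messages. Since $L=O(k\log n)$ and $\mathrm E|B_j|=O(m\log n/k^j)$, we have
$$\mathrm E[S]\le m\,k^2(\log n)^{O(h)}=m\cdot2^{O(\sqrt{\log n\log\log n})}.$$
Theorem 4.4 gives the message bound and the absence of false cycles.

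For each arc that ever becomes cyclic, fix a simple cycle through it that exists at the first such time. These cycles depend only on the input. With probability at least $1-1/(2n)$, for every $j<h$, any $k^j$ consecutive vertices of any of these cycles include a vertex of $B_j$. Assume this event and that of Lemma 5.2. Since $|V|\le n^2\le k^h$, every $j$-segment of such a cycle has at most $k^j$ arcs, for all $j\le h$.

It now suffices to prove the following by induction on $j$: on any stretch of the cycle with at most $k^j$ arcs, the vertices in $B_{j-1}$ lie in one level-$j$ bag. This is clear for $j=0$.

Let $Q$ be a stretch with at most $k^{j+1}$ arcs, and let $u$ be its first vertex in $B_j$. By induction, two vertices of $B_j$ that are at most $k^j$ arcs apart are within distance $2$ in $H_j$. To reach another vertex $v\in B_j$ of $Q$, start at $u$ and repeatedly jump to the farthest vertex of $B_j$ that is at most $k^j$ arcs ahead and not beyond $v$. Two consecutive jumps advance by more than $k^j$ arcs, so fewer than $2k$ jumps suffice. Thus $\mathrm{dist}_{H_j}(u,v)\le r$.

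Let $c$ attain $M(u)$. Then $\mathrm{val}(c,v)\ge M(u)-r\ge M(v)-2r$. So every such $v$ belongs to the bag of $c$. The cycle is therefore covered, and Theorem 4.4 shows that its arcs are marked on time. ∎

## 6 Using trades to compute maximum flows

We work in a fixed network with the relay system of Lemma 5.1. For a flow $\varphi$, let $\operatorname{div}\varphi$ denote outflow minus inflow at each node. A demand vector $b$ is *feasible* if $\operatorname{div}\varphi=b$ for some flow $\varphi$ within the capacities. In this section put $L=\ln(16N)$ and $\mu=1/(8N)$.

**Lemma 6.1.** *Given capacities and demands $b$ of $O(\log n)$ bits, with $\|b\|_1\ge1$, we can compute a flow $\varphi$ within the capacities using $O(m\log^6n)$ messages. Its values are multiples of $2^{-B}$, for a fixed $B=O(\log n)$. If $b$ is feasible, then*
$$\|b-\operatorname{div}\varphi\|_1\le\Big(1-\frac1{32L}\Big)\|b\|_1 .$$

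*Proof.* Let $\beta=\|b\|_1/2$. Truncate all capacities at $\beta$, give the arcs between copies of a node capacity $\beta$, and put the demand of each node on its first copy. Feasibility is preserved. It suffices to prove the inequality on $V$, since merging copies does not increase the left side.

*The payoffs.* Start the parties afresh. Besides the agents of the arcs, create a level-$0$ agent with bag $\{v\}$ for every vertex $v$ with $b_v\neq0$. Give each level-$0$ agent $a$ a capacity $c_a$ and an affine *length* $\lambda_a(z)\le2$:

- For an arc $(u,v)$, the capacity is that of the arc, and $\lambda_a=\rho_z(u,v)+x_u-x_v$.
- For a source $v$, where $b_v>0$, take $c_a=b_v$ and $\lambda_a=\frac14-x_v$.
- For a sink $v$, where $b_v<0$, take $c_a=-b_v$ and $\lambda_a=\frac14+x_v$.

Let $\phi(t)=t\ln(t/\mu)-t+\mu$ for $t\ge\mu$, and $\phi(t)=0$ otherwise. This function is nonnegative, convex and differentiable, and $t\phi'(t)-\phi(t)=(t-\mu)^+$. Put
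$$\Lambda=16(\Gamma+2)/\beta,\qquad p_a=-\Lambda c_a\,\phi(\lambda_a).$$
Run all the Join calls. For $\tau=0$ the arcs have length $2\eta\le\mu$, so $P\le\Lambda\|b\|_1\phi(\frac14)=O(\Gamma\log n)$. By Lemma 4.3 we reach stability after $O(m\log^6n)$ messages, and after at most $N^2$ trades.

*Paths are long.* Take a simple path from a source $v$ to a sink $w$. Close it into a cycle through the ground vertex, letting the agents of $v$ and $w$ play the arcs $(0,v)$ and $(w,0)$.

The proof of Lemma 4.1 applies to this cycle. Cut the cycle at $0$ as well as at the vertices of $B_j$, and let $i$ be the largest index for which the path meets $B_i$. The ground vertex is available to every party. For $j\le i$, each $j$-segment has an endpoint other than $0$, so the required brokers exist. Lemma 5.1 provides the required bags.

Write $\lambda_a$ for $\lambda_a(z_a)$. We have $d_e\le\lambda_a$ on ordinary arcs, and $d_e\le\lambda_a-\frac18$ on the two ground arcs. So the lengths along the cycle sum to at least $\frac14$. The cycle has at most $N$ arcs, so the values $(\lambda_a-\mu)^+$ along it sum to at least $\frac18$. If $b$ is feasible, a path decomposition of a flow that routes it gives
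$$\sum_ac_a(\lambda_a-\mu)^+\ge\beta/8.$$

Now let $f_a=\Lambda c_a\phi'(\lambda_a)$, so that $0\le f_a\le\Lambda c_aL$. Replace each base payoff by the affine function $-f_a\lambda_a(z)$. This is its tangent at $z_a$ up to a constant, so $z_a$ remains the maximizer. The maximum $F_a$ drops by $\Lambda c_a(\lambda_a-\mu)^+$. Since $\Phi\le0$ before the replacement, afterwards
$$\sum_aF_a\le-\Lambda\beta/8.\tag{6.1}$$

*Trades are arcs.* Regard a trade with the term $\theta(\gamma\rho(u,v)-\delta(u,v))$ as a virtual arc $(u,v)$. It is *sold* by the lower party and *bought* by the upper one, and it may carry any flow $\varphi\in[(1-\gamma)\theta,(1+\gamma)\theta]$. At $z^\tau$ the term equals
$$\theta\big(\gamma|\tau_u-\tau_v|+\tau_u-\tau_v\big)=\max_\varphi\ \varphi\cdot(\tau_u-\tau_v),\tag{6.2}$$
plus a multiple of $\eta$ that does not depend on $\tau$.

Let $\mathrm{sell}_a(\tau)$ and $\mathrm{buy}_a(\tau)$ be the sums of (6.2) over the arcs that $a$ sold and bought. The agent of a real arc counts that arc as bought, with $\gamma=1$ and $\theta=f_a$. For a source or a sink, let $\mathrm{buy}_a(\tau)=f_a(\frac14\mp\tau_v)$.

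The objective of $a$ at $z^\tau$ is at most $F_a$. By Property 3.1(c), there are therefore constants $\kappa_a$ with
$$\mathrm{buy}_a(\tau)-\mathrm{sell}_a(\tau)\ge\kappa_a\quad\text{for all }\tau\in[-\tfrac14,\tfrac14]^{U_a}.$$
The multiples of $\eta$ from the trades cancel in the sum over all parties, and those from real arcs total at most $2\eta\sum_af_a\le1$. So (4.1) and (6.1) allow us to take $\sum_a\kappa_a\ge\Lambda\beta/8-\Gamma-1$.

Visit the tiers from the top down. When the turn of party $a$ comes, the flows on the arcs it sold are already fixed. It chooses the flows on the arcs it bought so as to maximize
$$\min_\tau\Big[\sum_{\text{bought}}\varphi\cdot(\tau_u-\tau_v)-\sum_{\text{sold}}\varphi\cdot(\tau_u-\tau_v)\Big].$$
By (6.2) and the minimax theorem, this value is at least $\kappa_a$. A source or a sink has nothing to choose, and satisfies the same inequality with $\mathrm{buy}_a(\tau)$ in place of the first sum.

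Each virtual flow is rounded to one of $N^{12}$ equally spaced points of its interval before it is passed down. The total rounding error is at most $1$, and passing a flow down costs no more than the trade did.

Add the inequalities of all the parties. The virtual arcs cancel. Let $\varphi$ be the resulting flow on the real arcs, and let $\xi_v$ be $f_a$ at a source, $-f_a$ at a sink, and zero elsewhere. For every $\tau\in[-\frac14,\frac14]^V$ we get
$$\langle\operatorname{div}\varphi-\xi,\tau\rangle+\tfrac14\|\xi\|_1\ \ge\ \Lambda\beta/8-\Gamma-2=\Lambda\beta/16.$$
Minimizing over $\tau$ gives
$$\|\xi\|_1-\|\operatorname{div}\varphi-\xi\|_1\ge\Lambda\beta/4.$$

Divide $\varphi$ and $\xi$ by $2\Lambda L$. Then $\varphi$ obeys the capacities, whether or not $b$ is feasible, and each $\xi_v$ lies between $0$ and $b_v$. For feasible $b$,
$$\|b-\operatorname{div}\varphi\|_1\le\|b\|_1-\|\xi\|_1+\|\xi-\operatorname{div}\varphi\|_1\le\Big(1-\frac1{16L}\Big)\|b\|_1.$$
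Finally, round $\varphi$ down to multiples of $2^{-B}$, with $B$ large enough that the norm changes by at most $1/(32L)$. ∎

*Proof of Theorem 1.3.* We use binary search on the integer value of the flow. To test a value, apply Lemma 6.1 repeatedly to the residual capacities and the residual demand. Passing to residuals preserves feasibility. So if an iteration misses the promised decrease, the value is infeasible. Otherwise, after $O(\log^2n)$ iterations, the residual demand has norm less than $1$.

In that case we round the net flow on the links. For $i=B,B-1,\dots,1$, call a number *odd* if it is an odd multiple of $2^{-i}$. A node has an odd number of links with odd flow exactly when its residual demand is odd. Pair up these links at each node. They split into closed trails and open trails, and each node with odd residual demand ends exactly one open trail.

Push $2^{-i}$ units along each trail. For an open trail, choose the direction that reduces the absolute residual demand at one end. The absolute demand at the other end grows by at most the same amount, so the norm does not increase. The capacities are integers and remain satisfied. Each bit costs $O(m)$ messages. At the end the residual demand is integral and has norm less than $1$, so it is zero. The total cost is $O(m\log^9n)$ messages.

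For bipartite matching use the usual flow network. Simulate its source and its sink by two copies of a spanning tree, with capacity $n$ in both directions on every link. ∎

**Corollary 6.2.** *Suppose two players each hold some of the arcs of an $n$-vertex directed graph with integer capacities of size $n^{O(1)}$. They can compute the exact value of a maximum $s$–$t$ flow, with no error, using $n\log^{O(1)}n$ bits in expectation.*

*Proof.* Form a network from two $n$-cliques, one carrying the capacities of each player. Join corresponding vertices by paths of $n$ links, with a large capacity in both directions. The network has $O(n^2)$ links and is known to both players, so its preprocessing is free. The $i$-th links of the paths form a cut, and these $n$ cuts are disjoint. The players choose one at random and simulate the algorithm of Theorem 1.3 on its two sides. Only one message is in transit at a time, so they communicate only when it crosses the cut. This happens $O(n\log^9n)$ times in expectation. ∎
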